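# The Hausdorff dimension of Ricci limit spaces: a sharp bound, and integrality up to dimension nine

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

A pointed measured Gromov–Hausdorff limit of complete $n$-manifolds with $\mathrm{Ric}\ge K$ is an $\mathrm{RCD}(K,n)$ space. Every $\mathrm{RCD}(K,N)$ space $(X,d,\mathfrak m)$ with $N<\infty$ has an *essential dimension*: an integer $k\le N$ such that the tangent cone is $\mathbb R^k$ almost everywhere [CN, BS]. A question going back to Cheeger and Colding [CC] asks whether the Hausdorff dimension of a collapsed limit equals $k$, and in particular whether it is an integer.

**Best previous results.**

- Collapsed limits satisfy $k\le\dim_HX\le n-1$ ([CC]; [DG] for RCD spaces), and spaces with $k=1$ are one-dimensional [KL]. So the answer is yes for $n\le3$.
- Pan and Wei [PW] constructed counterexamples for large $n$.
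- Weyl's law holds on compact RCD spaces under an additional integrability hypothesis [AHT], but it can fail for large $N$ [DHPW].

To my knowledge, the question has remained open in low dimensions, starting with $n=4$, and the optimal bound for $\dim_HX$ in terms of $k$ and $n$ was unknown. This account is from memory, as I could not search the literature. We settle both problems.

For $k\geq1$ put
$$D(k,N)=\frac{k-1+\sqrt{(k-1)(N-1)}}2,\qquad \Lambda(k,N)=\max\{k,D(k,N)\},$$
and put $\Lambda(0,N)=0$. Note that $\Lambda$ is strictly increasing in $k$.

**Theorem A.** *Let $X$ be an $\mathrm{RCD}(K,N)$ space of essential dimension $k\ge1$.*

1. *Bounded subsets of $X$ have upper box dimension at most $\Lambda(k,N)$. In particular, $k\le\dim_HX\le\Lambda(k,N)$.*
2. *If $D(k,N)<k$, then $\mathcal H^k$ is locally finite and has the same null sets as $\mathfrak m$. If $X$ is also compact, its Laplace eigenvalues satisfy Weyl's law:*
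$$\#\{i:\lambda_i\le\lambda\}\sim(2\pi)^{-k}\omega_k\mathcal H^k(X)\lambda^{k/2}.$$
3. *For all integers $1\le k\le n$, some limit of complete $n$-manifolds with $\mathrm{Ric}\ge0$ has essential dimension $k$ and Hausdorff dimension exactly $\Lambda(k,n)$. If $D(k,n)\ge k$, then $\mathcal H^k$ is not locally finite on this limit.*

The inequality $D\le k$ is equivalent to $(k-1)(N-1)\le(k+1)^2$. Since $(k+1)^2-8(k-1)=(k-3)^2$, we obtain the following.

**Corollary B.** *For $n\le9$, the Hausdorff dimension of every Ricci limit of $n$-manifolds equals its essential dimension. For every $n\ge10$ there is such a limit of dimension $D(3,10)=1+3/\sqrt2$. Weyl's law holds on every compact $\mathrm{RCD}(K,N)$ space with $N<9$.*

For $n>10$, multiply the ten-dimensional example by shrinking tori.

As a by-product, we remove the noncollapsing hypothesis from Antonelli's theorem on Gromov's width conjecture [A].

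**Theorem C.** *There are $\epsilon(n),C(n)>0$ such that every complete connected $n$-manifold with $\mathrm{Ric}\ge-\epsilon(n)$ and $\mathrm{Scal}\ge1$ has Urysohn width $\mathrm{UW}_{n-2}\le C(n)$.*

**Method.** We use the rank-improvement scheme of [A]: induct on the number of almost Euclidean directions, and control balls of top rank through the wedge $du^1\wedge\dots\wedge du^k$ of a splitting map. The volume estimates of [A], and those of Ge, Kong–Zhu and Koirala cited there, do not control covering numbers under collapse. We therefore run the scheme with covering numbers in place of volume. The new ingredient is a Jacobian comparison for Hausdorff measure (Proposition 4), which lets us count the balls of top rank.

## 2. Results used

Measures have full support, and a point has essential dimension $0$. We freely use Bishop–Gromov and Laplacian comparison, the Poincaré inequality, and compactness of normalized pointed RCD spaces. Let $X$ be $\mathrm{RCD}(-1,N)$ with essential dimension $1\le k<N$, and put $q=N-k$.

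**(F1) Structure** [MN, BS, AHT]. There is a Borel set $\mathcal R$ of full measure, consisting of points with unique tangent $\mathbb R^k$, on which
$$\theta(x)=\lim_{r\to0}\frac{\mathfrak m(B_r(x))}{\omega_kr^k}\in(0,\infty).$$
Moreover, $\mu:=\theta^{-1}\mathfrak m=\mathcal H^k|_{\mathcal R}$.

**(F2) Calculus** [G, H]. A *test function* is a bounded Lipschitz $f\in D(\Delta)$ with $\Delta f\in W^{1,2}\cap L^\infty$. Test functions are dense in $D(\Delta)$ and include cutoffs. Their gradients generate the tangent module, which has rank $k$.

The Hessian is bounded from $D(\Delta)$ to $L^2$. For Lipschitz $f,g\in D(\Delta)$ we have $\nabla f\cdot\nabla g\in W^{1,2}$, with the usual product rule. Test functions satisfy, weakly,
$$\tfrac12\Delta|\nabla f|^2-\nabla f\cdot\nabla\Delta f\ge|\mathrm{Hess}f|^2+\frac{(\Delta f-\mathrm{tr\,Hess}f)^2}{q}-|\nabla f|^2.$$

**(F3) Heat kernel** [JLZ, J]. For each $\sigma\in(0,1]$, with $C=C(N,\sigma)$,
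$$\frac{e^{-d(x,y)^2/((4-\sigma)t)-Ct}}{C\,\mathfrak m(B_{\sqrt t}(x))}\le p_t(x,y)\le\frac{Ce^{-d(x,y)^2/((4+\sigma)t)+Ct}}{\mathfrak m(B_{\sqrt t}(x))}.$$
The upper bound also holds for $\sqrt t|\nabla p_t|$ and $t|\partial_tp_t|$. In addition,
$$|\nabla p_t|^2/p_t\le e^{2t/3}\partial_tp_t+\tfrac N{2t}e^{4t/3}p_t.$$
We write $P_t$ for the heat semigroup. By Stein's maximal theorem, $g\mapsto\sup_tP_t|g|$ is bounded on $L^2$.

**(F4) Convergence** [AH, AHT, AHPT]. Along a convergent sequence of pointed $\mathrm{RCD}(-1,N)$ spaces, heat kernels converge pointwise and strongly in $W^{1,2}$. Equi-Lipschitz functions that vanish at the base points and have uniformly bounded Laplacians subconverge strongly in $W^{1,2}_{\rm loc}$, and their Laplacians converge weakly. Inner products of the gradients of all these functions converge strongly in $L^1_{\rm loc}$.

**(F5) Polar coordinates** [CM, De]. Fix $o\in X$ and let $\rho=d(o,\cdot)$. Geodesics do not branch. The maximal unit-speed minimizing geodesics $\gamma:(0,L_\gamma)\to X$ from $o$, called *rays*, are disjoint and cover almost all of $X$. There is a disintegration
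$$\int g\,d\mathfrak m=\int\!\!\int_0^{L_\gamma}g(\gamma(t))h_\gamma(t)\,dt\,d\pi(\gamma),$$
where $h_\gamma$ is positive and locally Lipschitz, and
$$-C_N\Big(1+\frac1{L_\gamma-t}\Big)\le\frac{h_\gamma'}{h_\gamma}\le C_N\Big(1+\frac1t\Big).\tag{1}$$
For locally Lipschitz $g$, we have $\nabla g\cdot\nabla\rho=(g\circ\gamma)'$ almost everywhere. Away from $o$, the Laplacian $\Delta\rho$ is locally a measure, with absolutely continuous part $(h_\gamma'/h_\gamma)\mathfrak m$.

We put $\tau_o(x)=\sup\{d(x,y):\rho(y)=\rho(x)+d(x,y)\}$. This is a Borel function of $(o,x)$, and $\tau_o(\gamma(t))=L_\gamma-t$.

**(F6) Splitting maps** [CC, BPS]. In any $\mathrm{RCD}(K,N)$ space, call $B_r(x)$ *$(j,\delta)$-split* if there is a harmonic map $u:B_{4r}(x)\to\mathbb R^j$, which is $C_N$-Lipschitz on $B_{2r}(x)$, such that
$$\int_{B_{2r}(x)}\big(|G-I|^2+r^2|\mathrm{Hess}\,u|^2\big)\,d\mathfrak m\le\delta\,\mathfrak m(B_{2r}(x)),\qquad G_{il}=\nabla u^i\cdot\nabla u^l.$$
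Given $\delta$, this holds whenever the normalized space $(X,d/r,x)$ has curvature bound sufficiently close to $0$ and is sufficiently close to a Euclidean space of dimension at least $j$.

## 3. Rank improvement and the wedge estimate

**Lemma 1.** *Let $s>0$, and suppose that $\mathcal H^s$ vanishes on every $\mathrm{RCD}(0,N)$ space of essential dimension less than $k$. Given $\delta,\eta>0$, there is $c\in(0,1)$ such that every ball $B_r(x)$ in an $\mathrm{RCD}(-cr^{-2},N)$ space satisfies one of the following.*

- *(a) It contains a $(k,\delta)$-split ball with radius in $[cr,r]$.*
- *(b) Its closure is covered by finitely many balls with radii $r_i\ge cr$ and $\sum r_i^s\le\eta r^s$.*

*Proof.* Otherwise, take counterexamples with $c\to0$, normalize $r=1$, and pass to an $\mathrm{RCD}(0,N)$ limit.

If the limit has essential dimension less than $k$, its closed unit ball has a finite cover by open balls with $\sum r_i^s<\eta$. This cover transfers to late terms of the sequence and gives (b).

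If not, some point within distance $1/2$ of the base point has a Euclidean tangent of dimension at least $k$. Applying (F6) at a small fixed scale near this point gives (a) for late terms. Both cases are contradictions. ∎

From here through Proposition 5, $X$ is as in Section 2.

**Lemma 2.** *If $B_r(x)$ is $(k,\delta)$-split and $r,\delta\le1$, then every Borel set $E\subset B_r(x)$ satisfies*
$$\frac{\mathfrak m(E)}{\mathfrak m(B_r(x))}\le C_N\Big(\frac{\mu(E)}{r^k}\Big)^{1/k}+C_N\sqrt\delta.$$

*Proof.* Normalize $r=1$ and $\mathfrak m(B_1(x))=1$. Let $\chi$ be a $2$-Lipschitz cutoff that equals $1$ on $B_1(x)$ and is supported in $B_2(x)$. Set
$$J=|du^1\wedge\dots\wedge du^k|^2=\det G,\qquad Z_i=\sum_j\mathrm{cof}(G)_{ij}\nabla u^j.$$
Then $Z_i\cdot\nabla u^j=J\delta_{ij}$ and $|\mathrm{div}(\chi Z_i)|\le C(1+|\mathrm{Hess}\,u|)$. For $\nu=u_*(\chi J\mathfrak m)$ and $g\in C_c^1(\mathbb R^k)$, it follows that
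$$\Big|\int\partial_ig\,d\nu\Big|=\Big|\int g(u)\,\mathrm{div}(\chi Z_i)\,d\mathfrak m\Big|\le C\sup|g|.$$
Thus $\nu$ has a compactly supported BV density. By the Sobolev inequality, its norm in $L^{k/(k-1)}$ (in $L^\infty$ if $k=1$) is at most $C$.

For compact $E\subset\mathcal R\cap B_1(x)$ we get
$$\mathfrak m(E)-C\sqrt\delta\le\int_EJ\,d\mathfrak m\le\nu(u(E))\le C|u(E)|^{1/k}\le C\mu(E)^{1/k}.$$
Inner regularity gives the general case. ∎

## 4. Differentiating the density

On a smooth weighted manifold, $\nabla\log\theta\cdot\nabla f=\Delta f-\mathrm{tr\,Hess}f$. A nonsmooth version is proved in [BGHZ] under a lower bound on volume ratios. We need a version without that hypothesis. The proof uses a heat-flow commutator, as in the work of Ambrosio–Trevisan and in [BS].

Put $\ell_t(x)=-\log\big((4\pi t)^{k/2}p_t(x,x)\big)$. This function is locally Lipschitz. By (F1) and (F4), $\ell_t\to\log\theta$ almost everywhere as $t\to0$.

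**Lemma 3.** *There is a measurable vector field $W$ such that, for every $f\in D(\Delta)$,*
$$\nabla\ell_t\cdot\nabla f\longrightarrow\Delta f-\mathrm{tr\,Hess}f=W\cdot\nabla f\quad\text{in }L^2\text{ as }t\to0.$$

*Proof.* First let $f$ be a test function. For $0<s\le t/2\le1/2$, put
$$w=p_s(x,\cdot),\qquad v=p_{t-s}(x,\cdot),\qquad I(s)=\int w\,\nabla f\cdot\nabla v\,d\mathfrak m.$$
Integration by parts and the definition of the Hessian give
$$I(t/2)=-\tfrac12\int p_{t/2}(x,\cdot)^2\Delta f,\qquad I'(s)=\int\big[\Delta f\,\mathrm{div}(w\nabla v)-2\,\mathrm{Hess}f(\nabla v,\nabla w)\big].$$

To identify $I(0+)$, consider the locally Lipschitz map $F:X\to L^2$ given by $F(z)=p_{t/2}(z,\cdot)$. Let $F_f$ be its derivative along $\nabla f$, defined coordinatewise in an orthonormal basis. By (F3), $\|F_f\|$ grows at most exponentially. At Lebesgue points $x$ of $F_f$,
$$I(s)=\big\langle P_sF_f(x),\,p_{t/2-s}(x,\cdot)\big\rangle\longrightarrow\langle F_f(x),F(x)\rangle.$$
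Since $\|F(x)\|^2=p_t(x,x)$, this limit equals $-\frac12p_t(x,x)\nabla\ell_t\cdot\nabla f$ almost everywhere. Therefore
$$\nabla\ell_t\cdot\nabla f(x)=\frac1{p_t(x,x)}\Big[\int p_{t/2}(x,\cdot)^2\Delta f+2\int_0^{t/2}I'(s)\,ds\Big].\tag2$$

By (F3),
$$v+\sqrt t|\nabla v|+t|\Delta v|\le Cp_t(x,x),\qquad w+\sqrt s|\nabla w|\le Cp_{2s}(x,\cdot).$$
Since $\int_0^{t/2}((st)^{-1/2}+t^{-1})\,ds\le2$, we obtain
$$|\nabla\ell_t\cdot\nabla f|\le C\sup_{s\le t}P_s\big(|\Delta f|+|\mathrm{Hess}f|\big).\tag3$$

We now compute the limit of (2). By (F2) and Lebesgue differentiation, almost every $x\in\mathcal R$ is a Lebesgue point of $\Delta f$ and admits test functions $u^1,\dots,u^k$ and a constant matrix $(c_{ij})$ such that:

- $\nabla u^i\cdot\nabla u^j$ has Lebesgue value $\delta_{ij}$ at $x$;
- $|\mathrm{Hess}f-\sum c_{ij}\,du^i\otimes du^j|$ has Lebesgue value $0$ at $x$;
- $\sum c_{ii}=\mathrm{tr\,Hess}f(x)$.

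By the estimate that gave (3), replacing $\Delta f$ by $\Delta f(x)$ and $\mathrm{Hess}f$ by $\sum c_{ij}\,du^i\otimes du^j$ changes the right side of (2) by $o(1)$. The terms containing $\Delta f(x)$ then contribute exactly $\Delta f(x)$.

Rescale distances by $t^{-1/2}$. By (F4), the functions $(u^i-u^i(x))/\sqrt t$ subconverge to Lipschitz harmonic functions on $\mathbb R^k$. These are linear, with orthonormal gradients. For fixed $s/t$, (F4), the Gaussian tail bounds and the explicit Euclidean kernel give
$$\frac t{p_t(x,x)}\int(\nabla u^i\cdot\nabla v)(\nabla u^j\cdot\nabla w)\,d\mathfrak m\longrightarrow\tfrac12\delta_{ij}.$$
The left side is bounded by $C(s/t)^{-1/2}$, so we may integrate in $s/t\in(0,\frac12)$. The Hessian term in (2) therefore tends to $-4\cdot\frac12\cdot\frac12\sum c_{ii}=-\mathrm{tr\,Hess}f(x)$.

By (3) and the maximal theorem, the convergence holds in $L^2$, and it extends by density to all $f\in D(\Delta)$. Finally, gradients of test functions generate a module of finite rank. Hence $\nabla\ell_t$ converges locally in measure, and we let $W$ be its limit. ∎

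## 5. A Jacobian comparison for Hausdorff measure

Put $a_*=D(k,N)-(k-1)$. In polar coordinates, the density of $\mu$ is $h_\gamma/\theta$.

**Proposition 4.** *Let $a>a_*$. For every $o\in X$, almost every ray $\gamma$ from $o$, and almost every $t\in(8,12)$ with $t<L_\gamma$,*
$$\frac{h_\gamma(t)}{\theta(\gamma(t))}\le\frac{C(N,k,a)}{\min\{1,L_\gamma-t\}^{a}}\cdot\frac{h_\gamma(t/2)}{\theta(\gamma(t/2))}.$$

The exponent comes from an elementary inequality. For $\kappa>0$ let $A(\kappa)=\frac12(\sqrt{\kappa(\kappa+q)}-\kappa)$. Then $4A(1+A/\kappa)=q$, so computing a discriminant shows that
$$-H(H+b)\le A(\kappa)\Big(\frac{H^2}\kappa+\frac{b^2}q\Big)\qquad\text{for all }H,b\in\mathbb R.\tag4$$
As $\kappa\downarrow k-1$, we have $A(\kappa)\to a_*$. Fix $\kappa>k-1$ with $A(\kappa)<a$.

*Proof.* Let $\Omega=\{1<\rho<20\}$.

**Step 1: a viscous distance function.** This regularization is in the spirit of Varadhan and of Gigli–Tamanini. For small $\varepsilon>0$ set
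$$U=\int_0^\infty e^{-t/\varepsilon^2}p_t(o,\cdot)\,dt,\qquad\varphi=-\varepsilon\log U.$$
On $\Omega$, the function $U$ is positive and locally Lipschitz, and $\Delta U=\varepsilon^{-2}U$. Hence
$$y:=\Delta\varphi=\frac{|\nabla\varphi|^2-1}\varepsilon.\tag5$$
By (F2), $\varphi$ agrees locally with test functions.

Substitute $t=\varepsilon\xi$ in the integral. The function $\xi+\rho^2/(4\xi)$ has minimum value $\rho$, attained only at $\xi=\rho/2$. The Gaussian bounds with $\sigma$ small therefore give two facts, uniformly on $\Omega$:

- $\varphi\to\rho$ as $\varepsilon\to0$;
- the times $t\notin[\varepsilon/4,20\varepsilon]$ contribute $O(e^{-c/\varepsilon})U$, even if the integrand is multiplied by $e^{2t}(1+1/t)$.

Cauchy–Schwarz, the last inequality in (F3), and integration by parts in $t$ now give
$$\frac{|\nabla U|^2}U\le\int_0^\infty e^{-t/\varepsilon^2}\Big(\frac{e^{2t/3}}{\varepsilon^2}+\frac{Ne^{4t/3}}{2t}\Big)p_t\,dt\le\Big(\frac1{\varepsilon^2}+\frac{C_N}\varepsilon\Big)U.$$
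Thus $|\nabla\varphi|^2\le1+C_N\varepsilon$ and $y\le C_N$. The gradients $\nabla\varphi$ converge weakly to $\nabla\rho$. Since $|\nabla\rho|=1$, they converge strongly in $L^2_{\rm loc}(\Omega)$.

Put $C_0=C_N+1$ and $z=C_0-y\ge1$. Integrating against cutoffs shows that $z$ is bounded in $L^1_{\rm loc}(\Omega)$ and that
$$z\,\mathfrak m\rightharpoonup C_0\mathfrak m-\Delta\rho.\tag6$$

**Step 2: Bochner's inequality.** Set
$$H=\mathrm{tr\,Hess}\,\varphi,\qquad b=y-H=W\cdot\nabla\varphi,\qquad\Phi=z^{-a},$$
$$E=|\mathrm{Hess}\,\varphi|^2+\frac{|\mathrm{Hess}\,\varphi(\nabla\varphi,\cdot)|^2}{\varepsilon z}+\frac{b^2}q.$$
Let $\chi\ge0$ be a test function with compact support in $\Omega$. Test the Bochner inequality (F2) for $\varphi$ against $a\chi z^{-a-1}$. Using (5) and $\varepsilon\nabla y=2\,\mathrm{Hess}\,\varphi(\nabla\varphi,\cdot)$, we get
$$\int\chi\,\nabla\varphi\cdot\nabla\Phi\le\frac\varepsilon2\int\Phi\,\Delta\chi-a\int\chi z^{-a-1}(E-2).\tag7$$

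Choose an orthonormal frame with $\nabla\varphi=|\nabla\varphi|e_1$. The coefficient of $\mathrm{Hess}\,\varphi(e_1,e_1)^2$ in $E$ is
$$\frac{\varepsilon z+|\nabla\varphi|^2}{\varepsilon z}=\frac{1+\varepsilon C_0}{\varepsilon z}\ge\frac1{\varepsilon z}.$$
Cauchy–Schwarz on the diagonal entries gives
$$E\ge\frac{H^2}{k-1+\varepsilon z}+\frac{b^2}q,\qquad\text{and also}\qquad E\ge\frac{H^2}k.$$

Let $c=(a-A(\kappa))/2$. Where $k-1+\varepsilon z\le\kappa$, inequality (4) and Young's inequality give
$$zH=C_0H-H(H+b)\le(a-c)E+C.$$
Elsewhere we have $z^{-a}\le C\varepsilon^a$, and Young's inequality gives $zH\le(a-c)E+Cz^2$. In both cases,
$$\Phi H\le(a-c)z^{-a-1}E+C\Phi+C\varepsilon^az.$$
Since $\mathrm{div}(\Phi\nabla\varphi)=\nabla\varphi\cdot\nabla\Phi+\Phi H+\Phi b$, combining this with (7) yields
$$-\int\Phi\,\nabla\varphi\cdot\nabla\chi+c\int\chi z^{-a-1}E\le\int\chi\Phi(b+C)+\frac\varepsilon2\int\Phi\Delta\chi+C\varepsilon^a\int\chi z.\tag8$$
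Here $c$ and $C$ depend only on $N,k,a$.

**Step 3: the limit $\varepsilon\to0$.** We have $\Phi|b|\le\frac c2z^{-a-1}E+Cz$. So (8) bounds $z^{-a-1}E$, and hence $z^{-a-1}b^2$, in $L^1_{\rm loc}$.

The functions $z^{1-a}$ are locally uniformly integrable, because $z\ge1$ is bounded in $L^1_{\rm loc}$ and $a>0$. By Cauchy–Schwarz, so are the functions
$$\Phi|b|=(z^{-a-1}b^2)^{1/2}(z^{1-a})^{1/2}.$$

Pass to a subsequence along which $\Phi\rightharpoonup\Psi$ weakly-$*$ in $L^\infty$ and $b\to W\cdot\nabla\rho$ almost everywhere. By uniform integrability and Egorov's theorem, $\Phi b\rightharpoonup\Psi\,W\cdot\nabla\rho$ in $L^1_{\rm loc}$. Thus (8) gives
$$-\int\Psi\,\nabla\rho\cdot\nabla\chi\le\int\chi V,\qquad V:=\Psi\,(W\cdot\nabla\rho+C)\in L^1_{\rm loc}(\Omega).\tag9$$
By approximation, (9) holds for all Lipschitz $\chi\ge0$ with compact support in $\Omega$.

For every rational $\lambda>0$ we have $z^{-a}\ge\lambda^{-a}(1-z/\lambda)$. Pass to the limit using (6), and take absolutely continuous parts. This gives, almost everywhere,
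$$\Psi\ge\lambda^{-a}\Big(1-\frac{C_0-h_\gamma'/h_\gamma}\lambda\Big).$$
Use (1), and at each point take $\lambda$ comparable to a large multiple of $1+1/\tau_o$. We obtain
$$c\min\{1,\tau_o\}^a\le\Psi\le1.\tag{10}$$

**Step 4: restricting (9) to rays.** Let $T_s$ move points a distance $s\in(0,1)$ toward $o$ along rays. Let
$$Q_sg(x)=\min_{x'}\Big\{g(x')+\frac{d(x,x')^2}{2s}\Big\}$$
be the Hopf–Lax semigroup. For Lipschitz $g$, it satisfies $\partial_sQ_sg+\frac12|\nabla Q_sg|^2\le0$ almost everywhere.

Take a Lipschitz $\chi\ge0$ with compact support in $\{2<\rho<15\}$. For $\lambda>0$ put
$$\zeta_s=\frac{Q_s(\rho+\lambda\chi)-Q_s\rho}\lambda.$$
This function is Lipschitz, is supported in $\{2\le\rho\le16\}$, and satisfies $0\le\zeta_s\le\sup\chi$. On $\Omega$ we have $Q_s\rho=\rho-s/2$, so $\partial_s\zeta_s+\nabla\rho\cdot\nabla\zeta_s\le0$. Testing (9) with these functions gives
$$\int\zeta_s\Psi\le\int\chi\Psi+\int_0^s\!\!\int\zeta_{s'}V\,d\mathfrak m\,ds'.$$

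For almost every $x\in\Omega$, the unique minimizer defining $Q_s\rho(x)$ is $T_sx$. Minimizers $x_\lambda$ for the perturbed problem converge to it as $\lambda\to0$, and $\chi(x_\lambda)\le\zeta_s(x)\le\chi(T_sx)$. Hence $\zeta_s\to\chi\circ T_s$. As measures on $\{2<\rho<15\}$, we conclude that
$$(T_s)_*(\Psi\mathfrak m)\le\Psi\mathfrak m+\int_0^s(T_{s'})_*(V\mathfrak m)\,ds'.$$

Compare densities in polar coordinates, for rational $s$. On almost every ray, for almost every $t$ with $t$ and $t+s$ in $I_\gamma:=(2,\min\{15,L_\gamma\})$,
$$(\Psi h_\gamma)(t+s)-(\Psi h_\gamma)(t)\le\int_t^{t+s}Vh_\gamma.$$
Therefore, in the sense of distributions on $I_\gamma$,
$$(\Psi h_\gamma)'\le(W\cdot\nabla\rho+C)\,\Psi h_\gamma.\tag{11}$$

**Step 5: the density along rays.** We use the double-obstacle idea of Gigli and Mosconi [GM]. Fix $s\in(0,1)$ and let
$$\psi(x)=\sup_{x'}\Big\{\rho(x')-\frac{d(x,x')^2}{2s}\Big\}-\frac s2.$$
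Then $\psi\le\rho$, with equality on $\{\tau_o\ge s\}$. By Laplacian comparison, there is $M$ such that $\Delta\psi\ge-M$ and $\Delta\rho\le M$ on $\Omega$.

Let $f\in\rho+W_0^{1,2}(\Omega)$ minimize
$$\int_\Omega\tfrac12|\nabla f|^2+M(\psi-f)_++M(f-\rho)_+.$$
The penalty is $M$-Lipschitz in $f$, so $|\Delta f|\le M$. Replacing $f$ by $\min\{f,\rho\}$ lowers the functional by at least $\frac12\int|\nabla(f-\rho)_+|^2$, so $f\le\rho$. In the same way, $f\ge\psi$. Hence $\nabla f=\nabla\rho$ almost everywhere on $\Omega\cap\{\tau_o\ge s\}$.

Applying Lemma 3 to a cutoff of $f$ gives
$$\nabla\ell_t\cdot\nabla\rho\to W\cdot\nabla\rho\quad\text{in }L^2(\{2\le\rho\le15,\ \tau_o\ge s\}).$$
Let $s\downarrow0$ and take a diagonal sequence $t_i\to0$. On almost every ray, $(\ell_{t_i}\circ\gamma)'\to W\cdot\nabla\rho$ in $L^2_{\rm loc}(I_\gamma)$, while $\ell_{t_i}\circ\gamma\to\log\theta\circ\gamma$ almost everywhere. So $\log\theta\circ\gamma$ has a locally absolutely continuous representative with derivative $W\cdot\nabla\rho$.

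By (11), the function $e^{-Ct}\Psi h_\gamma/\theta$ is therefore nonincreasing on $I_\gamma$, outside a null set. Compare its values at $t/2$ and $t$, and use (10). ∎

## 6. Counting split balls and closing the induction

Assume $\operatorname{diam}X>20$. Fix $x_0\in X$ and let $B=B_1(x_0)$. Constants in this section may depend on $X$, $x_0$ and $a$.

**Proposition 5.** *There is $\delta=\delta(N)>0$ with the following property. Let $a>a_*$ with $a\ne1$. Every disjoint family of $(k,\delta)$-split balls $B_i\subset B$ with radii $r_i\in[r,1]$ satisfies*
$$\mu(B_i)\ge cr_i^k,\qquad\sum_ir_i^k\le C(1+r^{1-a}).$$
*If $a<1$, then $\mu(B)<\infty$.*

*Proof.* Let $B'$ be a unit ball centered at distance $10$ from $x_0$. Let $o\in B'$, and let $B_t(x)\subset B$ with $t\le1$. Move $B_{t/2}(x)$ a distance $t/2$ toward $o$. By (1) and doubling,
$$\mathfrak m\big(B_t(x)\cap\{\tau_o\ge t/2\}\big)\ge3\beta\,\mathfrak m(B_t(x))\tag{12}$$
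for some $\beta=\beta(N)>0$. By Lemma 2, we can choose $\delta$ so that
$$E\subset B_i,\quad\mathfrak m(E)\ge\beta\,\mathfrak m(B_i)\quad\Longrightarrow\quad\mu(E)\ge cr_i^k.\tag{13}$$

Choose a Borel midpoint map $\mathrm{mid}:B\times B'\to B_7(x_0)$. For each $x\in B$, polar coordinates at $x$ and (1) show that $\mathrm{mid}(x,\cdot)_*(\mathfrak m|_{B'})\le C_N\mathfrak m$. Define
$$G_o=\{x\in B:\mathrm{mid}(x,o)\in\mathcal R,\ \theta(\mathrm{mid}(x,o))\ge\theta_0\}.$$
Since $\theta>0$ almost everywhere, for small enough $\theta_0>0$ we have
$$\mathfrak m\{o\in B':x\notin G_o\}\le\beta\,\mathfrak m(B')\qquad\text{for every }x\in B.\tag{14}$$

Now use polar coordinates at $o\in B'$. If $\gamma(t)\in G_o$, then $8<t<12$, and (1) gives
$$\frac{h_\gamma(t/2)}{\theta(\gamma(t/2))}\le\frac C{\theta_0}\int_1^2h_\gamma.$$
Integrating Proposition 4 over $t$ and $\gamma$ gives, uniformly in $o\in B'$,
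$$\mu\big(G_o\cap\{\tau_o\ge r/2\}\big)\le\frac C{\theta_0}\,\mathfrak m(B_2(o))\Big(1+\int_{r/2}^1s^{-a}ds\Big)\le C(1+r^{1-a}).\tag{15}$$

Fix $i$. By (14) and Markov's inequality, $\mathfrak m(B_i\setminus G_o)\le2\beta\,\mathfrak m(B_i)$ for a set of $o$ of measure at least $\frac12\mathfrak m(B')$. For these $o$, (12) and (13) give
$$\mu\big(B_i\cap G_o\cap\{\tau_o\ge r/2\}\big)\ge cr_i^k.$$
Average over $o$, sum over $i$, and apply (15). This bounds $\sum r_i^k$.

If $a<1$, let $r\to0$ in (15) to get $\mu(G_o)\le C$. Averaging over $o$ and using (14) gives $(1-\beta)\mu(B)\le C$. ∎

### Proof of Theorem A(1)

We induct on $k$, for all $N$ simultaneously. The case of a point is trivial. By continuity of $D$ in $N$, we may increase $N$ slightly and assume $N>k$. After rescaling, $X$ is $\mathrm{RCD}(-1,N)$ and has diameter greater than $20$. It suffices to treat $Y=\overline B_{1/2}(x_0)$.

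Fix $a>a_*$ with $a\ne1$, and put $\lambda=\max\{k,k-1+a\}$. Choose $s$ with
$$\Lambda(k-1,N)<s<\Lambda(k,N)\le\lambda.$$
By the induction hypothesis, Lemma 1 applies with this $s$. We use it with $\eta=4^{-s}$ and the $\delta$ of Proposition 5.

Let $t_j=2^{-j}t_0$, where $t_0\le1/4$ is small enough that the lemma applies at all radii up to $t_0$. Put $Y_0=Y$. For $j\ge1$, let $Y_j$ be the set of $x\in Y$ such that $B_t(x)$ satisfies alternative (a) for some $t\in[t_j,t_{j-1}]$.

A $4t_j$-separated subset of $Y_j$ yields disjoint split balls of radii at least $ct_j$. By Proposition 5 and doubling, any subset of $Y_j$ is therefore covered by $Ct_j^{-\lambda}$ balls of radius $t_j$ centered in that subset.

For $j\le J$ put
$$E_{j,J}=Y_j\setminus\bigcup_{j<i\le J}Y_i.$$
For fixed $J$, these sets partition $Y$. Every ball centered in $E_{j,J}$ with radius $t\in(t_J,t_j]$ satisfies alternative (b). Recenter the resulting cover on $E_{j,J}$ by doubling its radii. The new radii lie in $[ct,t/2]$, and the sum of their $s$-th powers is at most $t^s$.

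Start from the cover at scale $t_j$, and repeat this replacement on every ball of radius greater than $t_J$. The sum of the $s$-th powers of the radii never increases, and the final radii lie in $[ct_J,t_J]$. Hence $E_{j,J}$ is covered by at most
$$Ct_j^{-\lambda}(t_j/t_J)^s=Ct_J^{-\lambda}\,2^{-(J-j)(\lambda-s)}\tag{16}$$
balls of radius $t_J$.

Summing over $j$ shows that $Y$ is covered by $Ct_J^{-\lambda}$ such balls. Letting $a\downarrow a_*$ completes the induction. ∎

### Proof of Theorem A(2)

Here $a_*<1$. Take $a<1$ in the preceding proof, so that $\lambda=k$. By Proposition 5, $\mu$ is a Radon measure.

A point of $Y$ that lies in only finitely many $Y_j$ belongs to $\bigcap_{J\ge j}E_{j,J}$ for some $j$. By (16), such points form a set of Hausdorff dimension at most $s<k$.

At every other point of $Y$, Proposition 5 gives $\limsup_{t\to0}t^{-k}\mu(B_t(x))\ge c$. By the Vitali covering lemma, $\mu$-null sets of such points are $\mathcal H^k$-null. Hence $\mathcal H^k(X\setminus\mathcal R)=0$, and so $\mathcal H^k=\mu$.

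For Weyl's law, we show that the functions $g_J(x)=t_J^k/\mathfrak m(B_{t_J}(x))$ are uniformly integrable on $Y$. Fix an integer $L$ and let $J>L$. By (16) and doubling, the integral of $g_J$ over the balls covering $\bigcup_{j\le J-L}E_{j,J}$ is at most $C2^{-L(k-s)}$.

At the remaining points of $Y$, we have $\mu(B_{2^Lt_J}(x))\ge ct_J^k$, so
$$g_J(x)\le\frac{C_L}{\mathfrak m(B_{2^Lt_J}(x))}\int_{B_{2^Lt_J}(x)}\theta^{-1}\,d\mathfrak m.$$
These averages converge in $L^1(Y)$ as $J\to\infty$, because $\theta^{-1}\in L^1_{\rm loc}$. Since $L$ is arbitrary, uniform integrability follows.

If $X$ is compact, (F3) now shows that $(4\pi t)^{k/2}p_t(x,x)$ is uniformly integrable as $t\to0$. It converges almost everywhere to $\theta^{-1}$. Therefore
$$(4\pi t)^{k/2}\sum_ie^{-\lambda_it}\longrightarrow\mathcal H^k(X),$$
and Karamata's Tauberian theorem gives Weyl's law. ∎

## 7. Sharpness: proof of Theorem A(3)

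If $D(k,n)<k$, collapse the torus in $\mathbb R^k\times T^{n-k}$.

Otherwise, we use the Nabonnand–Wei warped products as in [PW], with several flat directions and the optimal exponent. Put
$$\kappa=k-1,\qquad q=n-k,\qquad\alpha=a_*/\kappa.$$
Then $\kappa\alpha\ge1$ and $q=4\kappa\alpha(1+\alpha)$. On $\mathbb R^{q+1}\times\mathbb R^\kappa$ consider the smooth complete metric
$$dr^2+f^2g_{S^q}+h^2|dy|^2,\qquad f=r(1+r^2)^{-1/4},\qquad h=(1+r^2)^{-\alpha/2}.$$
Its Ricci eigenvalues in the radial, flat and spherical directions are, respectively,
$$\frac{3q/2+\kappa\alpha}{(1+r^2)^2},\qquad\alpha\,\frac{1+q+(q/2-1-\kappa\alpha)r^2}{(1+r^2)^2},\qquad-\frac{f''}f+(q-1)\frac{1-f'^2}{f^2}-\kappa\frac{f'h'}{fh}.$$
They are nonnegative, because $q/2\ge2\kappa\alpha\ge1+\kappa\alpha$, $f''\le0$, $0<f'\le1$ and $h'\le0$.

Multiply the metric by $R^{-2}$ and replace $(r,y)$ by $(Rr,R^{1+\alpha}y)$. The base metric becomes $dr^2+(R^{-2}+r^2)^{-\alpha}|dy|^2$, and the spheres have radius at most $\sqrt{r/R}$.

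A subsequential limit as $R\to\infty$ contains the smooth open $k$-manifold $\{r>0\}$, with metric $dr^2+r^{-2\alpha}|dy|^2$. So its essential dimension is $k$. Since $\kappa\alpha\ge1$, the volume $r^{-\kappa\alpha}dr\,dy$ is infinite near $r=0$.

A path from $(0,y)$ to $(0,y')$ with maximal height $t$ has length at least $\max\{t,(R^{-2}+t^2)^{-\alpha/2}|y-y'|\}$. For every $t>0$, there is such a path of length at most $2t+t^{-\alpha}|y-y'|$. The limit distance is therefore comparable to $|y-y'|^{1/(1+\alpha)}$.

Thus the limit contains a set of Hausdorff dimension $\kappa(1+\alpha)=D(k,n)$. Part (1) gives equality. ∎

## 8. Proof of Theorem C

We use two results.

- **The Hodge obstruction** [A, Proposition 3.1]. There are $\delta(n),r_H(n)>0$ such that, if $\mathrm{Scal}\ge1$, $\mathrm{Ric}\ge-r^{-2}$ and $B_r(x)$ is $(n-1,\delta)$-split in the sense of (F6), then $r\le r_H$.
- **Width from content** [LLNR, P]. There is $\eta(n)>0$ with the following property. If every $R$-ball of a proper metric space has a cover by balls with $\sum r_i^{n-1}\le\eta R^{n-1}$, then $\mathrm{UW}_{n-2}\le R$.

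Since $\Lambda(n-2,n)=n-2$, Theorem A verifies the hypothesis of Lemma 1 for $N=n$ and $k=s=n-1$. Let $c$ be its constant for the above $\delta$ and $\eta$. Put $R=2r_H/c$ and $\epsilon(n)=cR^{-2}$.

The Hodge obstruction excludes alternative (a) for every $R$-ball. So (b) holds for every $R$-ball, and $\mathrm{UW}_{n-2}\le R$. ∎
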